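\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=30mm]{geometry}
\newtheorem{propo}{Proposition}[section]
\newtheorem{defi}[propo]{Definition}
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theor}[propo]{Theorem}
\numberwithin{equation}{section}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\cl}{\mathfrak{l}}
\newcommand{\GB}{\mathbf{G}}
\newcommand{\EB}{\mathbf{E}}
\newcommand{\PB}{\mathbf{P}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FQ}{\mathbb{F}_q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\End}{\mathrm{End}}
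\newcommand{\diag}{\mathrm{diag}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\om}{\varpi}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Character bounds for compact $p$-adic groups]{Character Levels and Character Bounds for Compact $p$-adic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the irreducible characters of groups such as $\SL_n(\ZZ_p)$ and $\Sp_n(\FQ[[t]])$, uniformly in the rank, the residue field, and the depth of the character. The main result extends the Larsen--Tiep bound for finite groups of Lie type to these groups, whose characters have not been classified. In large rank the proof is elementary, and it gives a new proof in the finite case as well. We deduce uniform bounds on representation growth in every characteristic and on the mixing time of conjugacy classes, and we solve the $p$-adic probabilistic Waring problem uniformly in the rank. It follows that a bounded convolution power of any nontrivial word map on a simply connected simple complex group is flat, with fibers having rational singularities.
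\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The group $\SL_n(\ZZ_p)$ permutes the points of projective space over $\ZZ/p^r\ZZ$. The permutation character has the form $1+\chi_1+\cdots+\chi_r$, where $\chi_i$ is irreducible of degree roughly $p^{i(n-1)}$. Suppose that $p$ is odd and $g$ is an involution whose $(-1)$-eigenspace has rank $s<n/2$. Counting fixed points, one finds that $\chi_r(g)$ is roughly $p^{r(n-s-1)}$. Thus $\chi_r(g)$ is about $\chi_r(1)^{1-s/n}$, whatever $p$ and $r$ may be.

For finite groups of Lie type, this behavior is now known to be the rule. Gluck \cite{Gl} bounded character ratios in terms of the size of the field. Exponential bounds were obtained in \cite{BLST} for elements whose centralizer lies in a proper split Levi subgroup. Guralnick, Larsen, and Tiep \cite{GLT1,GLT2} used their theory of character levels to obtain such bounds, uniformly in the field, for elements with small centralizer. Building on this, Larsen and Tiep \cite{LT} proved that
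\begin{equation}\label{lt}
 |\chi(g)|\leq\chi(1)^{1-c\log|g^S|/\log|S|}
\end{equation}
for every finite quasisimple group $S$ of Lie type, every $\chi\in\Irr(S)$, and every $g\in S$, with $c>0$ absolute. For related work on compact Lie groups, see \cite{AGL,CE}.

\smallskip
Is there such a bound for compact $p$-adic groups, or equivalently for all the groups $\SL_n(\ZZ/p^r\ZZ)$ and their relatives at once? The proof of \eqref{lt} rests, through \cite{GLT1}, on Deligne--Lusztig theory and the classification of the characters. No such classification is available here: already for $\GL_n(\ZZ_p)$ the problem is wild. To our knowledge, no bound of the form \eqref{lt}, uniform in the rank and in $r$, was known for these groups. The purpose of this paper is to prove one.

\smallskip
Let $\oo$ be a compact discrete valuation ring, of any characteristic, with uniformizer $\om$ and residue field $\FQ$ of characteristic $p$. Let $\GB$ be a simply connected semisimple group scheme over $\oo$ with absolutely almost simple fibers, and put
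$$G=\GB(\oo),\qquad G_r=\GB(\oo/\om^r),\qquad \bar G=G_1.$$
The image of $g\in G$ in $\bar G$ is denoted by $\bar g$. The {\it depth} of $\chi\in\Irr(G)$ is the least $r\geq0$ such that $\chi$ factors through $G_r$. We make two standing assumptions. The first is that $G$ has no nontrivial character of degree $1$, which is automatic once $|\bar G|$ exceeds an absolute constant. The second is that $p\neq2$ if $\GB$ is of type $B$.

Suppose that $G$ is classical, with natural module of rank $n$. Then $G$ has abelian unipotent subgroups isomorphic to additive groups of square matrices. A linear character of such a subgroup is given by a matrix with torsion entries, whose columns span a finite module. We define the {\it level} $\cl(\chi)$ to be the largest length of a module arising in this way from $\chi$; see Definition \ref{def-level}. In depth one this is a version of the rank studied by Gurevich and Howe \cite{GH}. Our first result says that the level controls the degree, as it does in \cite{GLT1}. Here and below, $c$ and $C$ denote positive absolute constants.

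\begin{theor}\label{main-degree}
Let $G$ be classical with $n$ sufficiently large, and let $j\in\ZZ_{\geq0}$.
\begin{enumerate}[\rm(i)]
\item If $\chi\in\Irr(G)$ has level $j$, then $q^{cnj}\leq\chi(1)\leq q^{Cnj}$.
\item $\sum_{\cl(\chi)\leq j}\chi(1)^2\leq q^{Cnj}$.
\end{enumerate}
\end{theor}

The main result of the paper is the following.

\begin{theor}\label{main-bound}
There is an absolute constant $c>0$ such that, for every $G$ as above, every $\chi\in\Irr(G)$, and every $g\in G$,
$$|\chi(g)|\leq\chi(1)^{1-c\,\log|\bar g^{\bar G}|/\log|\bar G|}.$$
\end{theor}

For classical groups we prove this with exponent $1-c\,\supp(\bar g)/n$, where the {\it support} $\supp(\bar g)$ is the codimension of a largest eigenspace of $\bar g$ over $\overline{\mathbb F}_q$. The characters $\chi_r$ above show that the exponent is optimal up to the value of $c$. Taking tensor products, we get the same bound for $\SL_n(\ZZ/N\ZZ)$ for all $n\geq3$ and all $N$, with $\supp(\bar g)$ replaced by the least support of $g$ modulo a prime divisor of $N$. Proposition \ref{scale} gives a version which also applies when $\bar g$ is central.

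For characters of depth one, Theorem \ref{main-bound} is \eqref{lt}. Our proof in large rank uses neither \cite{GLT1,GLT2,LT} nor Deligne--Lusztig theory.

For special linear groups we also show that the exponent tends to $0$ on almost regular elements, as it does for the finite groups in \cite{GLT1,GLT2}.

\begin{theor}\label{main-regular}
Let $G=\SL_n(\oo)$ and $g\in G$, and let $d$ be the largest dimension of an eigenspace of $\bar g$ over $\overline{\mathbb F}_q$. Then $|\chi(g)|\leq\chi(1)^{C\sqrt{d/n}}$ for all $\chi\in\Irr(G)$.
\end{theor}

Next we consider values of words.

\begin{theor}\label{main-word}
Let $w$ be a nontrivial reduced word of length $\ell$ in $d$ letters. There is $\eps=\eps(w)>0$ such that, if $|\bar G|$ is sufficiently large in terms of $w$, then
$$\int_{G^d}|\chi(w(g_1,\ldots,g_d))|\,dg_1\cdots dg_d\leq\chi(1)^{1-\eps}$$
for all $\chi\in\Irr(G)$. If $\rk\GB\geq C\ell$, one can take $\eps=c/\ell$.
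\end{theor}

We give three applications. First, $G$ has at most $D^C$ irreducible characters of degree at most $D$ (Corollary \ref{growth}). For rings of characteristic zero, a growth exponent independent of the rank is due to Aizenbud and Avni \cite{AA}, with a much better constant; see also \cite{LL}. We know of no earlier proof for $\FQ[[t]]$ with $q$ fixed.

Second, the random walk on $G$ defined by the class of $g$ mixes in $L^\infty$ after $O(\log|\bar G|/\log|\bar g^{\bar G}|)$ steps. The walk defined by a word mixes after a number of steps depending only on the word (Corollary \ref{mixing}). For finite simple groups of Lie type these are theorems of \cite{LT} and \cite{LST}, respectively.

Third, the corresponding morphisms of complex varieties are flat, and their fibers have rational singularities (Corollary \ref{frs}). Flatness was known from \cite{LT,LST}. Glazer and Hendel \cite{GlH}, who introduced the $p$-adic probabilistic Waring problem, proved the statement about words in a neighborhood of the identity.

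\smallskip
The proof of Theorem \ref{main-bound} in large rank has three steps. A Cayley transform compares products of random classical subgroups of $G$ with sums of random subspaces of its Lie algebra. This shows that only a small part of a large irreducible representation can restrict to small representations of a classical subgroup. We deduce that, on a large abelian unipotent subgroup, almost all linear constituents of $\chi$ are given by matrices of large length. Two applications of the Cauchy--Schwarz inequality then carry this information to an arbitrary element.

\smallskip
All characters are continuous. Random elements of compact groups and of their homogeneous spaces are taken with respect to the invariant probability measure, and $\PB$ and $\EB$ denote probability and expectation. We put $\rho_\chi=\chi/\chi(1)$, extend it linearly to the group algebra, and omit the subscript when $\chi$ is fixed. We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. A summand of a module is a direct summand. The values of $c$ and $C$ may change from line to line.

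\section{Preliminaries}

Variants of the following inequality are familiar from proofs of character rigidity; see for instance \cite{Be}.

\begin{lemma}\label{cs}
Let $\chi$ be a character of a finite group $\Gamma$, let $g\in\Gamma$, and let $\Gamma_1,\Gamma_2\leq\Gamma$. Then
$$|\rho(g)|^4\leq\EB_{u\in\Gamma_1,\,v\in\Gamma_2}\,\rho([[g,u],v]).$$
\end{lemma}

\begin{proof}
Put $z=\EB_{u\in\Gamma_1}g^u\in\CC\Gamma$. Since $\rho$ is a normalized positive trace,
$$|\rho(g)|^2=|\rho(z)|^2\leq\rho(z^*z)=\EB_u\rho([g,u]).$$
Hence $|\rho(g)|^4\leq\EB_u|\rho([g,u])|^2$. Now apply the displayed inequality to $[g,u]$ and $\Gamma_2$.
\end{proof}

\subsection{Matrices with torsion entries}
Let $R$ be $\oo$ or its unramified quadratic extension, let $L$ be its field of fractions, and put $Q=|R/\om R|$. Fix a character $\psi_0$ of $L$ which is trivial on $R$ but not on $\om^{-1}R$. The characters of the additive group $M_h(R)$ are the maps $X\mapsto\psi_0(\tr\Psi X)$ with $\Psi\in M_h(L/R)$.

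The {\it size} $|\Psi|$ of a matrix over $L/R$ is the order of the module spanned by its columns, or equivalently by its rows. Multiplication by matrices over $R$ does not increase the size. A random column vector $u$ over $R$ satisfies $\Psi u=0$ with probability $1/|\Psi|$.

\begin{lemma}\label{matrix}
Let $h\geq4$, $b\geq1$, and $\Psi\in M_h(L/R)$.
\begin{enumerate}[\rm(i)]
\item If $\Lambda$ is spanned by $2h$ independent random vectors of $R^h$, then $\EB\,[R^h:\Lambda]^h\leq4$.
\item At most $b^{3h}$ matrices in $M_h(L/R)$ have size at most $b$.
\item If $1\leq i\leq h$, and $U\in M_{i\times h}(R)$ and $U'\in M_{h\times i}(R)$ are independent and random, then $\PB(U\Psi U'=0)\leq|\Psi|^{-i^2/(12h)}$.
\item If $4\leq i<h$, and $\gamma,\gamma'\in\SL_h(R)$ are independent and random, then a given $i\times i$ submatrix of $\gamma\Psi\gamma'$ has size at most $b$ with probability at most $b^{3i}|\Psi|^{-i^2/(12h)}$.
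\end{enumerate}
\end{lemma}

\begin{proof}
Counting Hermite normal forms gives
$$\sum_{\Lambda}[R^h:\Lambda]^{-h}=\prod_{i=1}^h(1-Q^{-i})^{-1}<4,$$
where the sum is over the submodules of finite index. A given $\Lambda$ contains $2h$ random vectors with probability $[R^h:\Lambda]^{-2h}$, which proves (i). By duality, the same formula shows that $(L/R)^h$ has at most $4b^h$ submodules of order at most $b$. So the number in (ii) is at most $4b^{2h}\leq b^{3h}$ if $b\geq2$. It is $1$ if $b<2$.

For (iii) we may assume $\Psi\neq0$. Let $P(i,j)$ be the probability that $U\Psi U'=0$ when $U$ has $i$ rows and $U'$ has $j$ columns. Then $P(i,j)=\EB|\Psi U'|^{-i}$. By Jensen's inequality, $P(i,j)^t\leq P(ti,j)$ for every integer $t\geq1$, and similarly in the second variable. If $\Lambda$ is spanned by the columns of $U'$, then $|\Psi U'|\geq|\Psi|/[R^h:\Lambda]$. Therefore (i) gives
$$P(i,i)^{\lceil h/i\rceil\lceil2h/i\rceil}\leq P(h,2h)\leq4|\Psi|^{-h}\leq|\Psi|^{-h/2}.$$
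The exponent on the left is at most $6h^2/i^2$.

For (iv), note that the rows of any $U$, and the columns of any $U'$, lie in summands of rank $i$. As $\SL_h(R)$ is transitive on such summands, the probability in question is at most $\PB_{\gamma,\gamma'}(|U\gamma\Psi\gamma'U'|\leq b)$ for all $U,U'$. Averaging, it is at most $\PB_{U,U'}(|U\Psi U'|\leq b)$. Since $U\Psi U'$ is additive in $U'$, none of its values is more likely than $0$. Now apply (ii) and (iii).
\end{proof}

\subsection{Classical groups}
From here to the end of \S5, $G$ is one of $\SL(V)$, $\SU(V)$, $\Sp(V)$, $\Spin(V)$, where $V=R^n$ and $n$ exceeds a suitable absolute constant. We have $R=\oo$ except in the unitary case.

In the linear case let $V'$ be the dual of $V$; otherwise let $V'=V$. In all cases there is an invariant perfect pairing $(\,,):V\times V'\to R$, linear in the first variable. (This is where we use the assumption on type $B$.) Outside the linear case, $(y,x)=\varepsilon\overline{(x,y)}$ with $\varepsilon=\pm1$. A submodule is {\it totally singular} if the form, and in the orthogonal case the quadratic form, vanishes on it. In the linear case we agree that any two vectors of $V$, or any two of $V'$, are orthogonal, and that all submodules are totally singular.

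For $x\in V$ and $y\in V'$ define $x\wedge y\in\End(V)$ by
$$(x\wedge y)(v)=(v,y)x-\varepsilon(v,x)y,$$
omitting the second term in the linear case. Suppose that $A\leq V$ and $B\leq V'$ are totally singular and orthogonal to each other. Then the elements $1+\sum_ix_i\wedge y_i$ with $x_i\in A$ and $y_i\in B$ form an abelian subgroup $N(A,B)$ of $G$. In the spin case these elements are identified with their canonical lifts, which are products of elements $1+xy$ of the Clifford algebra. The commutator relations used below hold for these lifts.

A {\it hyperbolic family of length $m$} consists of $e_1,\ldots,e_m\in V$ and $f_1,\ldots,f_m\in V'$, each sequence spanning a totally singular submodule, with $(e_i,f_j)=\delta_{ij}$. It determines an embedding $\SL_m(R)\to G$. If $m=2h$, we call
$$N(\langle e_1,\ldots,e_h\rangle,\langle f_{h+1},\ldots,f_{2h}\rangle)\cong M_h(R)$$
an {\it $h$-block}. It is the upper right corner of $\SL_{2h}(R)$, and it is normalized by $\SL_h(R)\times\SL_h(R)$.

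\begin{lemma}\label{witt}
\begin{enumerate}[\rm(i)]
\item Any $j$ vectors of $V\cup V'$ are orthogonal to a hyperbolic family of length at least $n/2-j-1$.
\item Let $u_1,\ldots,u_j\in V$ be linearly independent modulo $\om$, with $j\leq n/8$. Then there are $u_1^*,\ldots,u_j^*\in V'$, spanning a totally singular submodule, with $(u_i,u_l^*)=\delta_{il}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The linear case is immediate. Otherwise, the vectors in (i) lie in a nondegenerate summand of rank at most $2j$. Its orthogonal complement has anisotropic part of rank at most $2$, by Hensel's lemma.

For (ii), choose any $y_l$ with $(u_i,y_l)=\delta_{il}$, and a hyperbolic family of length $j$ orthogonal to all $u_i$ and $y_i$. Put $u_l^*=y_l+e_l+\sum_ic_{li}f_i$, and choose the $c_{li}$ to cancel the form on the span of the $y_l$. This is possible in the unitary case too, since the trace $R\to\oo$ is onto.
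\end{proof}

\section{Character level in compact classical groups}

\begin{defi}\label{def-level}
{\em The {\it weights} of $\chi\in\Irr(G)$ on an $h$-block are the linear constituents of its restriction, viewed as elements of $M_h(L/R)$. The {\it level} $\cl(\chi)$ is the largest value of $\log_Q|\Psi|$, over all weights $\Psi$ of $\chi$ on all blocks.}
\end{defi}

By a {\it random weight} we mean one chosen with probability proportional to its multiplicity. Its distribution is invariant under $\SL_h(R)\times\SL_h(R)$.

\begin{lemma}\label{lower}
If $\chi\in\Irr(G)$ has level $j$ and depth $r$, then $r\leq4j$ and $\chi(1)\geq q^{cnj}$.
\end{lemma}

\begin{proof}
All weights are killed by $\om^j$. So, for a maximal hyperbolic family, $\ker\chi$ contains $1+te_1\wedge f_2$ for all $t\in\om^jR$. By the Chevalley commutator relations, this normal subgroup contains the $2j$th congruence subgroup of every relative root subgroup. If $j=0$, these subgroups generate $G$.

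Suppose $j>0$. In each rank one subgroup $\SL_2$ or $\SU_3$, rewrite products of opposite root elements in the reverse order. The torus factors which appear show that $\ker\chi$ contains the $4j$th congruence subgroup of the maximal torus. Hence $r\leq4j$ by the Iwahori factorization.

Any block lies in an $h$-block with $h\geq n/5$, so $\chi$ has a weight $\Psi$ of size $Q^j$ on such a block. Split its columns into nearly equal halves, $\Psi=(\Psi_1,\Psi_2)$, with $|\Psi_1|\geq|\Psi|^{1/2}$, say. The matrices $(\Psi_1,\Psi_2+\Psi_1X)$, for $X$ over $R$, are also weights. There are at least $|\Psi_1|^{\lfloor h/2\rfloor}$ of them.
\end{proof}

Fix a hyperbolic family of even length $m$, with $12\leq m\leq n/2$, and let $H\leq G$ be the corresponding {\it classical subgroup}. This is $\SL_m(\oo)$ in the linear case. Otherwise it is $\SU(W)$, $\Sp(W)$, or $\Spin(W)$, where $W$ is the span of the family.

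\begin{lemma}\label{product}
There is an absolute constant $\kappa$ such that $H=X_1X_2\cdots X_\kappa$ for some $(m/2)$-blocks $X_i$ of $H$.
\end{lemma}

\begin{proof}
Put $l=m/2$. Call a subset {\it short} if it lies in a product of an absolutely bounded number of $l$-blocks of $H$. If $S=S^{-1}\ni1$ is a subset of measure greater than $1/4$ in a compact group, then $S^{12}$ is a subgroup. Indeed, otherwise elements of word length $0,3,6,9,12$ would give five disjoint translates of $S$.

\smallskip
(a) First we show that $\SL_m(R)$ is short. Let $N^\pm$ be its two off-diagonal blocks. By Whitehead's lemma, $\diag(x,x^{-1})\in(N^+N^-)^3$ for all $x\in\GL_l(R)$, and $\diag([x,y],1)$ is a product of three matrices of this form. By \cite{VW}, over a commutative ring of stable rank one, every element of $\SL_l$ with $l\geq3$ is a product of two commutators. Hence the block diagonal subgroup $M$ of $\SL_m(R)$ is short. So is $N^-MN^+$, which generates $\SL_m(R)$ and has measure at least $\prod_{i\geq1}(1-Q^{-i})>1/4$. The claim follows.

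\smallskip
(b) Outside the linear case, put $E=\langle e_1,\ldots,e_m\rangle$. Let $MN^+$ be its stabilizer in $H$, with Levi factor $M$, and let $N^-$ be the opposite unipotent radical. Put
$$E_1=\langle e_i\mid i\leq l\rangle,\qquad E_2=\langle e_{l+i}\mid i\leq l\rangle,\qquad E_3=\langle e_i+e_{l+i}\mid i\leq l\rangle.$$
The groups $N(E_i,E_j)$ with $i\neq j$ are blocks. We have $N(E_1,E_1)\subseteq N(E_3,E_1)N(E_2,E_1)$, and similarly for $E_2$. So $N(E,E)$ is short. It equals $N^+$ unless $H$ is symplectic and $p=2$.

In that case $N^+$ consists of all symmetric matrices, and $N(E,E)$ of those with diagonal in $2\oo$. For $\delta\in\{1,\om\}$, let $u_\delta\in N^+$ correspond to $\diag(\delta I_l,0)$, and let $X$ be the lower left block of $\SL_m(\oo)$. The commutators $[x,u_\delta]\in XX^{u_\delta}$, for $x\in X$, realize all diagonals $\pm(0,\ldots,0,\delta t_1^2,\ldots,\delta t_l^2)$. Every element of $\oo$ is congruent modulo $2$ to some $t^2+\om t'^2$. Arguing likewise with $E_1$ and $E_2$ interchanged, we see that $N^+$ is short.

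Similarly $N^-$ is short. The group $M$ is the product of $\SL_m(R)$ and the image of one coroot, and this image lies in $(N^+N^-)^3$. So $N^-MN^+$ is short by (a). It generates $H$ and has measure at least $\prod_{i\geq1}(1+q^{-i})^{-1}>1/4$.
\end{proof}

Fix such a factorization. For real $j\geq0$, let $\SC_j$ be the set of $\sigma\in\Irr(H)$ all of whose weights on $X_1,\ldots,X_\kappa$ have size at most $Q^j$.

\begin{corol}\label{count}
We have $\sum_{\sigma\in\SC_j}\sigma(1)^2\leq Q^{2\kappa mj}$.
\end{corol}

\begin{proof}
Consider the direct sum of finitely many distinct representations in $\SC_j$. The operators from $H$ span a space of dimension $\sum\sigma(1)^2$. By Lemma \ref{matrix}(ii), those from each $X_i$ span a space of dimension at most $Q^{3mj/2}$. Now use $H=X_1\cdots X_\kappa$.
\end{proof}

\section{Restriction to classical subgroups and bounds on character degrees}

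Keep $H$ as above and fix $r\geq1$. Let $H_r$ be the image of $H$ in $G_r$, and consider the probability distribution
$$\nu(g)=\PB_{x\in G_r}(g\in H_r^x)/|H_r|$$
on $G_r$. We will compare $\nu$ with an additive analogue.

Put $V_r=V/\om^rV$. Let $\gf=\End(V_r)$ in the linear case. Otherwise let $\gf$ consist of the skew-adjoint $X\in\End(V_r)$, where in the orthogonal case we require $(Xv,v)=0$ for all $v$. Let $U$ be a random summand of $V_r$ of rank $2m$, and say that $U$ {\it carries} $X\in\End(V_r)$ if $XV_r\subseteq U$. In the linear case, $U$ is instead a pair of independent random summands of rank $m$, in $V_r$ and in its dual. It carries $X$ if they contain the images of $X$ and of its transpose.

The elements of $\gf$ carried by $U$ form a group $\hf_U$, whose order does not depend on $U$. For $X\in\End(V_r)$, put
$$\nu^+(X)=\PB(U\mbox{ carries }X)/|\hf_U|.$$
This function is invariant under left and right multiplication by $\GL(V_r)$. On $\gf$ it is a probability distribution, with Fourier coefficients $\hat\nu^+(\psi)=\PB(\psi|_{\hf_U}=1)$. For a character $\psi$ of $\gf$, define $\Psi\in M_n(L/R)$ by $\psi(x\wedge y)=\psi_0((\Psi x,y))$.

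\begin{lemma}\label{additive}
Let $k=2\lceil48n^2/m^2\rceil$. Then the following statements hold.
\begin{enumerate}[\rm(i)]
\item $\nu(g)\leq q^{Cr}\nu^+(g-1)$ for all $g\in G_r$.
\item $\hat\nu^+(\psi)\leq|\Psi|^{-m^2/(12n)}$.
\item $\sum_\psi\hat\nu^+(\psi)^k\leq8$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $W$ be the span of our hyperbolic family, or the pair of spans in the linear case. If $g\in H_r^x$, then $x^{-1}W$ carries $g-1$. The nondegenerate subspaces, or the nondegenerate pairs, form an open orbit of the algebraic group. The order formulas for classical groups therefore show that the $G_r$-orbit of $W$ contains a proportion at least $q^{-Cr}$ of all $U$. They also give $|\hf_U|\leq q^{Cr}|H_r|$. The factor $q^{Cr}$ allows for the determinant, and for the kernel and cokernel of the spin covering.

\smallskip
(ii) We can generate $U$ by choosing $2m$ independent random vectors and then a random summand containing them. (In the linear case we choose $m$ vectors in each of the two spaces.) If $\psi$ is trivial on $\hf_U$, then $(\Psi x,y)=0$ for $x$ among the first $m$ vectors and $y$ among the last $m$. Apply Lemma \ref{matrix}(iii).

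\smallskip
(iii) We claim that the sum of $\hat\nu^+(\psi)^{k/2}$ over all $\psi$ with a given $\Psi$ is at most $4$. Let $\gf_0$ be the additive span of all $x\wedge y$. Unless $G$ is symplectic and $p=2$, we have $\gf_0=\gf$, so $\Psi$ determines $\psi$.

In the remaining case, the sum is the expected number of these $\psi$ which are trivial on $k/2$ independent groups $\hf_{U_i}$. This number is at most the index of $\gf_0+\sum_i\hf_{U_i}$ in $\gf$. Choose a basis $v_1,\ldots,v_n$ such that $\sum_iU_i$ is spanned by multiples $\om^{a_j}v_j$. The module $\gf/\gf_0$ is generated by the maps $v\mapsto(v,v_j)v_j$, and $\om^{2a_j}$ times the $j$th map lies in $\gf_0+\sum_i\hf_{U_i}$. So the index is at most $[V_r:\sum_iU_i]^2$. Since $km\geq2n$, the claim follows from Lemma \ref{matrix}(i).

By (ii) and Lemma \ref{matrix}(ii), the whole sum is at most
$$4\sum_\Psi|\Psi|^{-4n}\leq4\sum_{l\geq0}Q^{-nl}\leq8.\qedhere$$
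\end{proof}

\begin{propo}\label{cayley}
With $k$ as above, $|G_r|\,\nu^{*k}(1)\leq q^{Ckr}$.
\end{propo}

\begin{proof}
Let $T$ be the matrix $(\nu(g^{-1}g'))_{g,g'\in G_r}$. It is an average of orthogonal projections, so it is positive semidefinite. It commutes with left translations, and $|G_r|\nu^{*k}(1)=\tr T^k$.

Let $\tilde G$ be the full isometry group of $V_r$, or $\GL(V_r)$ in the linear case. In the finite general linear, unitary, symplectic, and orthogonal groups of large dimension, the proportion of elements without nonzero fixed vectors is at least an absolute constant $c>0$. This follows from the formulas of Rudvalis and Shinoda; see \cite{FS}. By averaging, there is $y\in\tilde G$ such that
$$\Omega=\{g\in G_r\mid 1-yg\mbox{ is invertible on }V_r\}$$
has density $\omega\geq c$ in $G_r$.

For $g\in\Omega$ put $S(g)=(1-yg)^{-1}$. This is the form of the Cayley transform used by Wall \cite{Wa}, and it works in every characteristic. Outside the linear case $S(g)+S(g)^*=1$, and in the orthogonal case $v\mapsto(S(g)v,v)$ is the given quadratic form. Thus $S$ maps $\Omega$ into a single coset of $\gf$. Its fibers have at most $q^r$ elements. Furthermore,
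$$S(g')-S(g)=S(g)\,yg\,(g^{-1}g'-1)\,S(g').$$
Lemma \ref{additive}(i) and the invariance of $\nu^+$ now give
$$\nu(g^{-1}g')\leq q^{Cr}\nu^+(S(g')-S(g))\qquad(g,g'\in\Omega).$$

Let $P$ be the projection onto the functions supported on $\Omega$. Expanding the trace as a sum over closed paths, and using Lemma \ref{additive}(iii), we obtain
$$\tr(PTP)^k\leq q^{Ckr}\,|\gf|\,(\nu^+|_\gf)^{*k}(0)=q^{Ckr}\sum_\psi\hat\nu^+(\psi)^k\leq8q^{Ckr}.$$
The matrices $PTP$ and $T^{1/2}PT^{1/2}$ have the same eigenvalues. The average of the conjugates of the latter by left translations is $\omega T$. Since $A\mapsto\tr A^k$ is convex on positive semidefinite matrices, $\omega^k\tr T^k\leq\tr(PTP)^k$, and the statement follows.
\end{proof}

Let $\pi_j\in\CC H_r$ be the sum of the central idempotents of those $\sigma\in\SC_j$ which factor through $H_r$, and put $z_j=\EB_{x\in G_r}\pi_j^x$. This central element of $\CC G_r$ acts in $\chi\in\Irr(G_r)$ by the scalar $\rho_\chi(\pi_j)\geq0$. The scalar is $1$ if $\cl(\chi)\leq j$. By Corollary \ref{count}, the coefficients of $z_j$ satisfy
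\begin{equation}\label{dominate}
 |z_j(g)|\leq Q^{2\kappa mj}\nu(g).
\end{equation}
Taking the trace of $z_j^k$ in the regular representation, we deduce from Proposition \ref{cayley} that
\begin{equation}\label{moment}
 \sum_{\chi\in\Irr(G_r)}\chi(1)^2\rho_\chi(\pi_j)^k\leq Q^{2\kappa mjk}q^{Ckr}.
\end{equation}

From now on put $h=\lfloor n/50\rfloor$. For the rest of this section, let $m$ be the largest even integer with $2\kappa m\leq h/48$. Then $k$ is bounded by an absolute constant.

\begin{proof}[Proof of Theorem \ref{main-degree}]
By Lemma \ref{lower}, the characters of level at most $j$ factor through $G_{4j}$, and we may assume $j\geq1$. Then (ii) follows from \eqref{moment} with $r=4j$. It implies the upper bound in (i), and the lower bound is in Lemma \ref{lower}.
\end{proof}

The level records only the largest weights. The next result shows that small weights are rare.

\begin{propo}\label{key}
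If $\Psi$ is a random weight of $\chi\in\Irr(G)$ on an $h$-block $Y$, then
$$\EB\,|\Psi|^{-4h}\leq\chi(1)^{-c}.$$
\end{propo}

\begin{proof}
We may assume that $\chi$ has depth $r\geq1$. By Lemma \ref{witt}(i), we can choose the hyperbolic family of $H$ orthogonal to that of $Y$, so that $H$ commutes with $Y$. By Lemma \ref{lower}, $\chi(1)\geq q^{crn}\geq q^{Ckr}$, as $n$ is large. Hence \eqref{moment} gives
\begin{equation}\label{small}
 \rho(\pi_j)\leq Q^{jh/48}\chi(1)^{-1/k}\qquad(j\geq0).
\end{equation}

Fix $b\geq1$, and let $\theta$ be the projection onto the sum of the weight spaces for $Y$ with weights of size at most $b$. It commutes with $H$. For an integer $l\geq1$, the image of $\theta(\pi_l-\pi_{l-1})$ is a direct sum of irreducible $H$-modules. Each of them has dimension at most $Q^{lh/48}$, and has a weight of size $Q^l$ on one of the $X_i$.

Joining the hyperbolic families of $X_i$ and $Y$, we obtain an $(h+m/2)$-block $Z_i$ which contains $X_i\times Y$ as its block diagonal part. Let $P_i$ be the probability that a random weight of $\chi$ on $Z_i$ has size at least $Q^l$, while its restriction to $Y$ has size at most $b$. Lemma \ref{matrix}(iv), applied to each orbit of weights, gives $P_i\leq b^{3h}Q^{-lh/24}$. Therefore
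$$\rho(\theta(\pi_l-\pi_{l-1}))\leq Q^{lh/48}\sum_{i=1}^\kappa P_i\leq\kappa b^{3h}Q^{-lh/48}.$$

Choose the real number $j$ with $Q^{jh/48}=\chi(1)^{1/(2k)}$. Summing over $l>j$ and adding \eqref{small}, we get
$$\PB(|\Psi|\leq b)=\rho(\theta)\leq(2\kappa+1)\,b^{3h}\chi(1)^{-1/(2k)}.$$
Summing over the possible sizes $1,Q,Q^2,\ldots$ yields $\EB|\Psi|^{-4h}\leq(4\kappa+2)\chi(1)^{-1/(2k)}$. The constant factor can be absorbed in the exponent, since $\chi(1)\geq2^{cn}$.
\end{proof}

\section{Bounds on character values}

\begin{propo}\label{scale}
There is an absolute constant $c_0>0$ with the following property. Let $g\in G$ and $a\in\ZZ_{\geq0}$, and let $E$ be a totally singular summand of $V$ of rank at most $h$. Suppose that the map $E\to V/E$ induced by $g$ has at least $s$ elementary divisors dividing $\om^a$. Then, for all $\chi\in\Irr(G)$,
$$|\chi(g)|/\chi(1)\leq\bigl(q^{an^2}\chi(1)^{-c_0}\bigr)^{s/n}.$$
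\end{propo}

\begin{proof}
(i) Choose $x_1,\ldots,x_s\in E$ with $gx_i\equiv\om^{a_i}u_i\pmod E$, where $a_i\leq a$ and the $u_i$ are linearly independent modulo $E+\om V$. Apply Lemma \ref{witt}(ii) to the $u_i$ together with a basis of $E$, and put $y_i=\om^{a-a_i}u_i^*$. The $y_i$ span a totally singular submodule, and
$$(x_i,y_j)=0,\qquad(gx_i,y_j)=\om^a\delta_{ij}.$$

Take a hyperbolic family of length $h$ orthogonal to all $x_i,gx_i,y_i,gy_i$, and let $B$ be spanned by its vectors $f_j$. Take a second family of length $h$, orthogonal to the same vectors, to the first family, and to $g^{-1}B$. Let $A$ be spanned by its vectors $e_j$. Both families exist by Lemma \ref{witt}(i), as at most $7h$ vectors are involved. Then $Y=N(A,B)$ is an $h$-block.

\smallskip
(ii) For independent random $\alpha_i\in A$ and $\beta_i\in B$, put
$$u=1+\sum_{i=1}^sgx_i\wedge\beta_i,\qquad v=1+\sum_{i=1}^s\alpha_i\wedge y_i.$$
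Each of $u$ and $v$ is uniformly distributed on a subgroup of $G$. The element $u^g=1+\sum_ix_i\wedge g^{-1}\beta_i$ commutes with $v$, because all the vectors $x_i,g^{-1}\beta_i,\alpha_i,y_i$ are mutually orthogonal. Among the vectors occurring in $u$ and $v$, the only nonzero pairings are those between $gx_i$ and $y_i$. Since $[g,u]=(u^g)^{-1}u$, we obtain
$$[[g,u],v]=[u,v]=1-\om^a\sum_{i=1}^s\alpha_i\wedge\beta_i\in Y.$$
The mean value of a character $\Psi$ of $Y$ at this element is $|\om^a\Psi|^{-s}\leq Q^{ahs}|\Psi|^{-s}$. Lemma \ref{cs} and Jensen's inequality now give
$$|\rho(g)|^4\leq Q^{ahs}\,\EB|\Psi|^{-s}\leq Q^{ahs}\bigl(\EB|\Psi|^{-4h}\bigr)^{s/(4h)},$$
where $\Psi$ is a random weight of $\chi$ on $Y$. Apply Proposition \ref{key}.
\end{proof}

We can now prove Theorem \ref{main-bound} in large rank, in the following form.

\begin{theor}\label{large}
Let $G$ be classical with $n$ sufficiently large. Then $|\chi(g)|\leq\chi(1)^{1-c\,\supp(\bar g)/n}$ for all $g\in G$ and $\chi\in\Irr(G)$. In particular, Theorem \ref{main-bound} holds for $G$.
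\end{theor}

\begin{proof}
Put $s=\supp(\bar g)$ and $\bar V=V/\om V$. Choose $t\leq h$ maximal such that some $x_1,\ldots,x_t\in\bar V$ span a totally singular subspace and the $2t$ vectors $x_i,\bar gx_i$ are linearly independent. Let $F$ be the span of these $2t$ vectors.

Suppose $t<h$. Write $\bar V=V_1\oplus V_2$ with $F\subseteq V_1$ and $\dim V_1\leq4t$, the sum being orthogonal outside the linear case. By maximality, $\bar gx\in F+\langle x\rangle$ for every singular $x\in V_2$. So every such $x$ is an eigenvector of the map $V_2\to V_2$ obtained from $\bar g$ by projection. Orthogonal singular vectors have the same eigenvalue, because their sum is singular. The nonzero singular vectors span $V_2$, and their orthogonality graph is connected. Hence this map is a scalar $\lambda$, and $s\leq\operatorname{rank}(\bar g-\lambda)\leq8t$.

Thus $t\geq\min(h,s/8)\geq s/60$ in all cases. By Hensel's lemma, the span of the $x_i$ lifts to a totally singular summand $E$ of $V$. The first statement follows from Proposition \ref{scale} with $a=0$.

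If $s<n/2$, then $\bar g$ acts on $\bar V$ as a scalar of $R/\om R$ plus a matrix of rank $s$. So $|\bar g^{\bar G}|\leq2Q^{2ns}$, and this inequality is trivial for $s\geq n/2$. It follows that $\log|\bar g^{\bar G}|/\log|\bar G|\leq Cs/n$, both sides being $0$ when $s=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-regular}]
(i) Put $m=2\lceil6\sqrt{nd}\rceil$. Enlarging $C$, we may assume that $n$ is large and $m\leq n/2$. Let $\chi$ have level $j$ and depth $r\geq1$, and use the notation of \S4 with this value of $m$. For every $\xi\in\Irr(G_r)$ we have $\EB_x\xi([g,x])=|\xi(g)|^2/\xi(1)$. Hence
$$|\chi(g)|^2\leq\sum_\xi\rho_\xi(\pi_j)|\xi(g)|^2=\sum_{x\in G_r}z_j([g,x]).$$
Now $[g,x]-1=g^{-1}x^{-1}(gx-xg)$. Apply \eqref{dominate} and Lemma \ref{additive}, and extend the sum to all $x\in\gf$. By Poisson summation,
\begin{equation}\label{poisson}
 |\chi(g)|^2\leq q^{2\kappa mj+Cr}\sum_{x\in\gf}\nu^+(gx-xg)\leq q^{2\kappa mj+Cr}\sum_{\Psi g=g\Psi}|\Psi|^{-12d}.
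\end{equation}

\smallskip
(ii) As modules over $\FQ[t]$, with $t$ acting by $\bar g$, the space $\bar V$ and its dual are generated by $d$ elements. By the Hermite normal form, $\FQ[t]^d$ has at most $4q^{di}$ submodules of index $q^i$. An endomorphism of $\bar V$ commuting with $\bar g$ is determined by its image and its values on $d$ generators. So at most $4q^{2di}$ of them have rank $i$, and at most $q^{5di}$ have rank at most $i$.

Suppose that $\Psi$ commutes with $g$ and has size $q^l$. Let $\lambda_i$ be the minimal number of generators of the column module of $\om^i\Psi$. Then $(\lambda_0,\lambda_1,\ldots)$ is a partition of $l$, for which there are at most $2^l$ choices. Given $\om^{i+1}\Psi$ and $\lambda_i$, two possibilities for $\om^i\Psi$ differ by $\om^{-1}Z$, where $Z\in M_n(\FQ)$ commutes with $\bar g$ and has rank at most $2\lambda_i$. So there are at most $2^lq^{10dl}\leq q^{11dl}$ such $\Psi$.

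The last sum in \eqref{poisson} is therefore at most $2$. By Lemma \ref{lower}, $|\chi(g)|\leq q^{Cmj}\leq\chi(1)^{C'm/n}$ with $C'$ absolute.
\end{proof}

\section{Groups of bounded rank}

In bounded rank it is enough to estimate fixed point ratios on coadjoint orbits. Similar uses of polynomial congruences appear in \cite{FL}. In the next two statements $\GB$ may be of any type. The constants may depend on its rank, and on $D$, $d$, and $w$, but not on $\oo$.

\begin{lemma}\label{remez}
Let $f$ be a polynomial over $\oo$, of degree at most $D$, in the entries of $\Ad(x_i)^{\pm1}$, $1\leq i\leq d$. Suppose that its reduction is not identically zero on $\GB(\overline{\mathbb F}_q)^d$. Then $\PB_{x\in G^d}(f(x)\in\om^j\oo)\leq Cq^{-cj}$ for all $j\geq0$.
\end{lemma}

\begin{proof}
The group $\GB$ is quasi-split and simply connected, so the maximal torus of a Borel subgroup is an induced torus. The big cell is therefore an open subscheme of an affine space over $\oo$, and boundedly many translates of it cover $G$. Multiplying $f$ by powers of the norms of the torus coordinates, which are units, we reduce to the following situation: $f$ is a polynomial on $\oo^N$, nonzero modulo $\om$, and $N$ and $\deg f$ are bounded.

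Normalize $|\om|=q^{-1}$. Let $F$ be a polynomial of degree $e\geq1$ in one variable, and let $\|F\|$ be the largest absolute value of a coefficient. For $x\in\oo$ we have $|F(x)|=\|F\|\prod|x-\alpha|$, the product being over the roots with $|\alpha|\leq1$. Hence $|F(x)|\leq q^{-j}\|F\|$ with probability at most $eq^{-j/e}$.

Now view $f$ as a polynomial in its last variable, and choose a coefficient $f_0$ which is nonzero modulo $\om$. If $|f|\leq q^{-j}$, then $|f_0|\leq q^{-j/2}$ or $|f|\leq q^{-j/2}|f_0|$. The result follows by induction on $N$.
\end{proof}

\begin{propo}\label{bounded}
Let $\chi\in\Irr(G)$ have depth $r\geq1$.
\begin{enumerate}[\rm(i)]
\item If $\bar g$ is not central, then $|\rho(g)|\leq Cq^{-cr}$.
\item If $w$ is a nontrivial word in $d$ letters, then $\EB_{x\in G^d}|\rho(w(x))|\leq Cq^{-cr}$.
\item $q^{cr}/C\leq\chi(1)\leq q^{r\dim\GB}$.
\end{enumerate}
\end{propo}

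\begin{proof}
By \cite{Bo}, nontrivial word maps on semisimple algebraic groups are dominant. If $r=1$, then (i) is Gluck's bound $|\rho(g)|\leq Cq^{-1/2}$ \cite{Gl}. Statement (ii) follows, since $w(x)$ is central modulo $\om$ with probability at most $Cq^{-c}$ by Lemma \ref{remez}.

Let $r\geq2$, and put $j=\lfloor r/2\rfloor$ and $\gf=\mathrm{Lie}(\GB)$. The kernel of $G_r\to G_{r-j}$ is $\gf/\om^j\gf$, with the adjoint action. By Clifford's theorem, the constituents of $\chi$ on it form the orbit of some $\lambda\in\gf^*/\om^j\gf^*$. This $\lambda$ is nonzero modulo $\om$, as the depth is $r$. Only the isotypic components fixed by $g$ contribute to $\chi(g)$, so
$$|\rho(g)|\leq\PB_{x\in G}(g^x\lambda=\lambda),\qquad\EB|\rho(w(x))|\leq\PB_{x\in G^d}(w(x)\lambda=\lambda).$$

The group $\GB(\overline{\mathbb F}_q)$ fixes no nonzero functional on its Lie algebra. Indeed, an invariant functional vanishes on the root spaces, hence on the coroots, and these span the Cartan subalgebra as $\GB$ is simply connected. Since this group is generated by the conjugates of $\bar g$, and also by the values of $w$, Lemma \ref{remez} applies to some coordinate of $g^x\lambda-\lambda$ and of $w(x)\lambda-\lambda$. This proves (i) and (ii).

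Finally, $\chi(1)^{-2}=\EB|\rho(x)|^2\leq\EB|\rho(x)|$. So (iii) follows from (ii) and from $|G_r|\leq q^{r\dim\GB}$.
\end{proof}

Lemma \ref{lower} and Proposition \ref{bounded} do not use our first standing assumption, and they show that it holds when $|\bar G|$ is large.

\begin{proof}[Proof of Theorem \ref{main-bound}]
By Theorem \ref{large} we may assume that the rank is bounded. We may also assume that $\bar g$ is not central and that $\chi$ has depth $r\geq1$. If $q^r$ is large, Proposition \ref{bounded} gives $|\rho(g)|\leq\chi(1)^{-c}$.

Otherwise there are only finitely many possibilities for $G_r$, and it suffices to show that $|\rho(g)|<1$. The group $G_r$ is perfect, so $\bar G$ is quasisimple, and the normal closure $N$ of $g$ in $G_r$ maps onto $\bar G$. Then $G_r/N$ is a perfect $p$-group, whence $N=G_r$. As $\chi(1)>1$, the element $g$ cannot act as a scalar.
\end{proof}

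\begin{corol}\label{growth}
There are absolute constants $C$ and $s_0$ such that, for every $G$ and every $D\geq1$, at most $D^C$ irreducible characters of $G$ have degree at most $D$, and
$$\sum_{1\neq\chi\in\Irr(G)}\chi(1)^{-s_0}\leq q^{-\rk\GB}.$$
\end{corol}

\begin{proof}
In large rank the first statement follows from Theorem \ref{main-degree}. In bounded rank, a character of depth $r\geq1$ has degree at least $\max(2,q^{cr}/C)\geq q^{c'r}$ for some absolute $c'>0$. So the characters of degree at most $D$ factor through a group of order at most $D^C$. In both cases nontrivial characters have degree at least $q^{c\rk\GB}$, and the second statement follows.
\end{proof}

\section{Word maps and products of conjugacy classes}

To prove Theorem \ref{main-word}, we follow vectors through the successive letters of the word. This method was used over finite fields in \cite{LS,LST}. Related estimates at small scales were obtained in \cite{GlH} for $\SL_n$ and in \cite{AGL} for compact unitary groups. The {\it saturation} of a set of vectors is the smallest summand of $V$ containing it.

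\begin{lemma}\label{ball}
Let $G$ be classical, let $w$ be a reduced word of length $\ell\geq1$, and suppose that $t=\lfloor n/(100(\ell+1))\rfloor\geq40$. Let $g$ be the value of $w$ at independent random elements $g_i$ of $G$, and let $a\in\ZZ_{\geq0}$. With probability at least $1-q^{-(a+1)tn/40}$, the hypothesis of Proposition \ref{scale} holds with $s=\lceil t/2\rceil$ for some $E$.
\end{lemma}

\begin{proof}
(i) Write $g=z_\ell\cdots z_1$, where each $z_j$ is some $g_i^{\pm1}$. We perform $t$ trials. In each trial we choose a vector $v_0$ and reveal $v_j=z_jv_{j-1}$ for $j=1,\ldots,\ell$ in turn. Let $F_j$ be the saturation of all vectors seen before $v_j$, including those of earlier trials. It has rank at most $n/100$. Put
$$\alpha_j=\sup\{\alpha\mid v_j\in F_j+\om^\alpha V\}.$$
We take $v_0$ to be the vector $e_1$ of a hyperbolic family orthogonal to $F_0$. Then $\alpha_0=0$, and the $t$ starting vectors span a totally singular summand $E$. We claim that, conditionally on everything revealed before $v_j$,
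\begin{equation}\label{step}
 \PB(\alpha_j\geq\alpha_{j-1}+i)\leq Q^{-in/5}\qquad(i\geq1).
\end{equation}
In particular, by induction, all $\alpha_j$ are almost surely finite.

\smallskip
(ii) Let $D$ be the saturation of the vectors on which $z_j$ has already been revealed. Since $z_{j-1}$ is not the letter inverse to $z_j$, we have $D\subseteq F_{j-1}$. Hence $v_{j-1}\equiv\om^\beta v\pmod D$ for some $\beta\leq\alpha_{j-1}$ and $v\notin D+\om V$. Conditionally on the past, $z_j$ is uniformly distributed on a coset of the pointwise stabilizer $G_D$ of $D$.

By Lemma \ref{witt} there is a singular $y\in V'$ with $(D,y)=0$ and $(v,y)=1$. There is also a totally singular summand $A$ of rank at least $n/4$, orthogonal to $D$, $v$, and $y$. For $x\in A$, the element $1+x\wedge y$ lies in $G_D$ and sends $v$ to $v+x$. Thus $z_jv$ is uniformly distributed, modulo $\om^i$, on a set of at least $Q^{in/4}$ vectors.

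On the other hand, since $F_j$ is a summand, the condition $\alpha_j\geq\beta+i$ confines $z_jv$ to one coset of $F_j+\om^iV$. This coset has at most $Q^{in/100}$ elements modulo $\om^i$, and \eqref{step} follows.

\smallskip
(iii) Let $\Sigma$ be the sum of the numbers $\alpha_\ell$ over the $t$ trials. By \eqref{step}, the conditional expectation of $Q^{(\alpha_j-\alpha_{j-1})n/10}$ is at most $2$. Hence $\EB\,Q^{\Sigma n/10}\leq2^{t\ell}\leq2^n$, and
$$\PB\bigl(\Sigma\geq(a+1)t/2\bigr)\leq2^nQ^{-(a+1)tn/20}\leq q^{-(a+1)tn/40}.$$
Adjoining the vectors $v_0$ and $v_\ell$ of the successive trials one at a time, we see that $E+gE$ has rank $2t$ and index at most $Q^\Sigma$ in its saturation. So the valuations of the $t$ elementary divisors of $E\to V/E$ have sum at most $\Sigma$. If $\Sigma<(a+1)t/2$, more than half of them are at most $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-word}]
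We may assume that $\chi\neq1$. First let $G$ be classical with $n\geq C\ell$. Choose $a\geq0$ maximal with $q^{an^2}\leq\chi(1)^{c_0/2}$. Proposition \ref{scale} and Lemma \ref{ball} give
$$\EB|\rho(g)|\leq\chi(1)^{-c_0t/(4n)}+q^{-(a+1)tn/40}\leq2\chi(1)^{-c_0t/(80n)}.$$
Here $t/n\geq1/(400\ell)$ and $\chi(1)\geq2^{cn}$. So the right-hand side is at most $\chi(1)^{-c/\ell}$, provided that $C$ is large enough.

In the remaining cases the rank is bounded in terms of $w$. Hence $q$ is large, and the result follows from Proposition \ref{bounded}(ii), (iii).
\end{proof}

Let $w^{*t}$ denote the product of $t$ copies of $w$ in disjoint sets of letters.

\begin{corol}\label{mixing}
Each of the following random elements of $G$ has a continuous density $f$ satisfying $|f-1|\leq q^{-\rk\GB}$ everywhere.
\begin{enumerate}[\rm(i)]
\item The product of independent random conjugates of $g_1,\ldots,g_t\in G$, provided that $\prod_i|\bar g_i^{\bar G}|\geq|\bar G|^C$.
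\item The value of $w^{*t}$ at independent random elements, provided that $w\neq1$, that $t\geq C/\eps(w)$, and that $|\bar G|$ is sufficiently large in terms of $w$.
\end{enumerate}
\end{corol}

\begin{proof}
Each distribution is a convolution of conjugation invariant measures, so it acts in $\chi\in\Irr(G)$ by a scalar $\lambda_\chi$. By Theorems \ref{main-bound} and \ref{main-word}, $|\lambda_\chi|\leq\chi(1)^{-s_0-2}$ when $C$ is large. By Corollary \ref{growth}, the Fourier series $f=\sum_\chi\lambda_\chi\chi(1)\bar\chi$ converges uniformly, and its nonconstant terms contribute at most $q^{-\rk\GB}$.
\end{proof}

\begin{corol}\label{frs}
Let $\GB$ be a simply connected simple algebraic group over $\CC$. The following morphisms are flat, and their fibers are reduced and have rational singularities.
\begin{enumerate}[\rm(i)]
\item The product map $\mathcal C_1\times\cdots\times\mathcal C_t\to\GB$, for conjugacy classes with $\sum_i\dim\mathcal C_i\geq C\dim\GB$.
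\item The word map $w^{*t}$, for $w\neq1$ and $t\geq C/\eps(w)$.
\end{enumerate}
\end{corol}

\begin{proof}
We use the criterion of \cite[Theorem 3.4]{AA}. Let $\phi:X\to Y$ be a morphism of smooth varieties over a finitely generated field $K$ of characteristic zero, and let $x\in X(K)$. Suppose that, for each finite extension $K'/K$, there are a non-archimedean local field $F\supseteq K'$ and a nonnegative, smooth, compactly supported measure on $X(F)$ which does not vanish at $x$ and whose push-forward has a continuous density. Then $\phi$ has the asserted properties at $x$.

Take a split model of $\GB$ and any point $x$ of the source, and choose $K$ over which they are defined. By \cite{Ca}, $K'$ embeds in $\QQ_p$ for infinitely many $p$, in such a way that finitely many prescribed nonzero elements become units. So we can arrange that $p$ is large and that the components $g_i$ of $x$ lie in $G=\GB(\ZZ_p)$. For (ii), apply Corollary \ref{mixing}(ii) to Haar measure.

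For (i), arrange also that $\Ad(g_i)-1$ keeps its rank $\dim\mathcal C_i$ modulo $p$. Then $|\bar g_i^{\bar G}|\geq p^{(\dim\mathcal C_i)/2}$ for large $p$. The invariant measure on the compact open subset $g_i^G$ of $\mathcal C_i(\QQ_p)$ is smooth, so Corollary \ref{mixing}(i) applies.
\end{proof}

\subsection*{Some final remarks}
We have not tried to optimize any constant. Two cases remain open. The first is type $B$ of unbounded rank in residue characteristic $2$, where the bilinear form on $V$ is not perfect. The second is the analogue of Theorem \ref{main-regular} for the other classical groups. There the Cayley transform bounds the sum of $\nu([g,x])$ only over those $x$ for which $1-x$ is invertible.

\end{document}
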